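\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Rt}{\widetilde{\mathbb R}}
\newcommand{\mbar}{\overline{m}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\wbar}{\overline{w}}
\newcommand{\cp}{\C P^2}
\newcommand{\cpq}{\overline{\C P^2}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Characteristic surfaces, homology cobordism and the slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove a $10/8$ theorem for characteristic surfaces in smooth 4--manifolds in which the genus has the optimal coefficient. The inequality is sharp for each value $b^+\le 8$. We use it to extend the $\Z_2$--homology cobordism invariants of Bohr and Lee from spin fillings to arbitrary fillings, and to replace their lower bound for the slice genus of a surgery knot by a sharp bound which is about twice as large. We also determine the minimal genus of every primitive class in $2\cp\#2\cpq$.
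\end{abstract}

\maketitle

\section{Introduction}

Furuta's $10/8$ theorem~\cite{Fu} is one of the few restrictions on smooth 4--manifolds which require neither definiteness nor a non--vanishing gauge theoretical invariant. C.~Bohr and R.~Lee~\cite{BL} derived from it two cobordism invariants $m$ and $\mbar$ of $\Z_2$--homology spheres, a criterion for infinite order in the cobordism group $\Theta^3_{\Z_2}$, and a lower bound for the slice genus of a knot with a prescribed surgery. Since then C.~Manolescu has proved a version of Furuta's theorem for manifolds with boundary~\cite{Ma2}, and its additive constant has been improved by Hopkins, Lin, Shi and Xu~\cite{HLSX} and, for certain signatures, by Liu and Qin~\cite{LQ}.

These results concern spin manifolds, whereas the filling at hand, for instance the trace of a surgery, usually comes only with a characteristic surface $F$. The customary remedy is to turn $F$ into a sphere, adding one copy of $S^2\times S^2$ for each handle, as in A.~Yasuhara's paper~\cite{Y}. The sphere is then blown down or collapsed to an orbifold point~\cite{A,FF}. In a closed manifold $Z$ this gives
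\[
g(F)\ge \tfrac18\bigl(F\cdot F-\sigma(Z)\bigr)-b^+(Z)-\text{const}.
\]
The method is used in~\cite{BL} and in the recent work of M.~Ue~\cite{U}; Stipsicz and Szab\'o~\cite{SS} use a related fibre sum. Bounds growing faster in $F\cdot F$ are known under further hypotheses, such as divisibility of $[F]$~\cite{Ro,Br}, non--zero Seiberg--Witten invariants, or the presence of $b^+$ disjoint surfaces of positive square~\cite{St}.

We show that a handle costs only half as much. For every characteristic surface in a closed 4--manifold with $b^+>0$,
\[
g(F)\ge \tfrac14\bigl(F\cdot F-\sigma(Z)\bigr)-2b^+(Z)+1
\]
(see Theorem~\ref{closed}), and the factor $\frac14$ is optimal for every value of $b^+$. This leads to invariants $M$ and $\Mbar$ with $m\le M\le\Mbar\le\mbar$ and to a stronger form of Theorem~1 of~\cite{BL} (see Theorem~\ref{basic}). It also gives the sharp form of the slice genus bound in Theorem~2 of that paper (see Theorem~\ref{surgery}). We find the best dependence on $b^+$ only for $b^+\le 8$; the expected general answer contains the $11/8$ conjecture, and we do not prove it.

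The proof applies finite dimensional approximation on the complement of $F$, in the spirit of~\cite{Fu,Ma1,Kh}, and relies on the description of monopoles on circle bundles by Mrowka, Ozsv\'ath and Yu~\cite{MOY}. As in~\cite{KLS} we work over the universal cover of the Picard torus, and as in~\cite{MMR} a \L ojasiewicz inequality controls the motion along the reducibles. The new ingredient is a non--linear boundary condition. It exists because the obstruction to it lives on a Stein manifold, whose homotopy dimension is half its real dimension. The shape of the result was suggested by the bounds for Heegaard Floer correction terms in terms of half the slice genus~\cite{Ra,JZ}.

\section{Bordism invariants from characteristic surfaces}

Manifolds and embedded surfaces are smooth, compact, connected and oriented. A closed surface in the interior of a 4--manifold is \emph{characteristic} if its class mod 2 is dual to $w_2$. For such a surface $F$ in a closed 4--manifold $Z$ consider the integer
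\[
\Delta(Z,F)=\tfrac14\bigl(F\cdot F-\sigma(Z)\bigr)-g(F),
\]
which is additive under connected sums of pairs. The following theorem is proved in Sections~\ref{bundles} and~\ref{bound}.

\begin{thm}\label{closed}
Let $F$ be a characteristic surface in a closed 4--manifold $Z$.
\begin{enumerate}
\item If $b^+(Z)\le 8$, then $\Delta(Z,F)\le\frac43 b^+(Z)$.
\item If $b^+(Z)\ge4$, then $\Delta(Z,F)\le 2b^+(Z)-3$.
\end{enumerate}
In particular $\Delta(Z,F)\le 2b^+(Z)$, and equality forces $b^+(Z)=0$.
\end{thm}

\begin{example}\label{hyper}
For $k\ge1$, a plane curve of degree $2k+1$ with an ordinary point of multiplicity $2k-1$ gives a characteristic surface $C_k\subset\cp\#\cpq$ of genus $2k-1$ and square $8k$. Here $\Delta=b^+=1$. A small sphere in a K3 surface has $\Delta=4$ and $b^+=3$. Connected sums of these pairs realize $\Delta=\lfloor\frac43b^+\rfloor$ for every $b^+$, so the first statement is sharp. Letting $k$ grow, we see that for no fixed $b^+>0$ does $\Delta$ stay bounded above if the coefficient of $g(F)$ is made smaller than one.
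\end{example}

\begin{cor}\label{mingenus}
Let $Z=2\cp\# b\,\cpq$ with $b\ge2$, and let $x\in H_2(Z;\Z)$ be primitive and characteristic with $x\cdot x-\sigma(Z)=8p$, $p\ge2$. Then the minimal genus of $x$ is $2p-2$.
\end{cor}

\begin{proof}
Theorem~\ref{closed} gives $\Delta\le2$, which is the lower bound. The sum of $C_1$, $C_{p-1}$ and $b-2$ exceptional spheres has genus $2p-2$ and represents a primitive characteristic class with the same square as $x$. By Wall's theorems~\cite{W1,W2}, the diffeomorphisms of $Z$ act transitively on such classes.
\end{proof}

For $b=2$ we may also reverse the orientation. Primitive classes which are not characteristic, or are characteristic with $p=0$, are represented by spheres~\cite{W1,W2}. Those with $p=\pm1$ are represented by tori but not by spheres~\cite{KeM}. Thus the minimal genus of every primitive class in $2\cp\#2\cpq$ is determined. Similarly, a characteristic class of square $-8n-1$ in $\cp\#2\cpq$ has genus at least $2n-2$, where~\cite{SS} gives $n/2$.

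Now let $\Sigma$ be a $\Z_2$--homology sphere, with Rokhlin invariant $R(\Sigma)\in\Z_{16}$. For a 4--manifold $X$ with boundary $\Sigma$ and a characteristic surface $F\subset X$ put
\begin{align*}
w(X,F)&=\tfrac54\sigma(X)-b_2(X)-\tfrac14F\cdot F-g(F),\\
\wbar(X,F)&=\tfrac54\sigma(X)+b_2(X)-\tfrac14F\cdot F+g(F).
\end{align*}

\begin{defn}
We set $M(\Sigma)=\max w(X,F)$ and $\Mbar(\Sigma)=\min\wbar(X,F)$, where $(X,F)$ ranges over all such pairs.
\end{defn}

Allowing only spin manifolds $X$ and small spheres $F$, one obtains the invariants $m(\Sigma)$ and $\mbar(\Sigma)$ of~\cite{BL}.

\begin{thm}\label{basic}
\mbox{}
\begin{enumerate}
\item The maximum and the minimum exist, and $m\le M\le\Mbar\le\mbar$.
\item We have $M(-\Sigma)=-\Mbar(\Sigma)$. Under connected sums $M$ is superadditive and $\Mbar$ is subadditive.
\item $M$ and $\Mbar$ depend only on the class in $\Theta^3_{\Z_2}$ and vanish on the zero class.
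\item The class of $\Sigma$ has infinite order if $M(\Sigma)>0$ or $\Mbar(\Sigma)<0$. It also has infinite order if one of these numbers is zero and $R(\Sigma)\ne0$.
\end{enumerate}
\end{thm}

\begin{proof}
Given two pairs $(X_1,F_1)$ and $(X_2,F_2)$ for $\Sigma$, form $Z=X_2\cup -X_1$ and join $F_1$ to $F_2$ by a tube. As $H^2(Z;\Z_2)$ splits along $\Sigma$, the resulting surface $F$ is characteristic. Since $b^+(Z)=b^+(X_2)+b^-(X_1)$,
\begin{equation}\label{glue}
w(X_1,F_1)-\wbar(X_2,F_2)=\Delta(Z,F)-2b^+(Z).
\end{equation}
The right hand side is non--positive by Theorem~\ref{closed}, and all values lie in $\frac14\Z$. This proves the first statement. The second follows by reversing orientations and taking boundary connected sums. Attaching a $\Z_2$--homology cobordism to $X$ keeps $F$ characteristic and changes neither $w$ nor $\wbar$. The 4--ball gives $0\le M(S^3)\le\Mbar(S^3)\le0$, so the third statement holds.

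For the last one it suffices to treat $M$. Suppose that $M(\Sigma)=w(X,F)\ge0$ and that $k\Sigma$ bounds a $\Z_2$--acyclic manifold for some $k>0$. Apply~\eqref{glue} to this manifold and the sum of $k$ copies of $(X,F)$. The left hand side is $kM(\Sigma)$, so Theorem~\ref{closed} gives $M(\Sigma)=0$ and $b^+(Z)=\Delta=0$. Now Donaldson's theorem~\cite{D} implies, for any characteristic surface $F'\subset Z$,
\begin{equation}\label{don}
\Delta(Z,F')\le-g(F')\qquad\text{if } b^+(Z)=0 .
\end{equation}
Hence $F$ is a sphere and $F\cdot F=\sigma(X)$. By the Kervaire--Milnor congruence~\cite{KeM}, $R(\Sigma)\equiv\sigma(X)-F\cdot F=0$.
\end{proof}

\begin{remark}
Let $\Sigma$ be given by a framed link with trace $X$ whose characteristic sublink is a knot $K$ with framing $n$ and slice genus $g^*(K)$. Then $\Sigma$ has infinite order if
\[
|n-5\sigma(X)|>4b_2(X)+4g^*(K).
\]
Theorem~3 of~\cite{U} has the same form, with eight times the Seifert genus in place of $4g^*(K)$ and with additive constants which can make it the better criterion when the genus is at most two.
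\end{remark}

\begin{example}
Let $L(n,1)$ be the result of $-n$ surgery on the unknot and $\Sigma=3L(3,1)\#-L(5,1)$. This bounds a negative definite manifold $P$, the sum of three disc bundles of Euler number $-3$ and the $A_4$ plumbing. The sum of the three $(-3)$--spheres is characteristic and gives $\Mbar(\Sigma)\le\frac12$. In the same way $\Mbar(-\Sigma)\le-\frac12$, so $M(\Sigma)=\Mbar(\Sigma)=\frac12$.

On the other hand $m(\Sigma)\equiv\frac14R(\Sigma)=\frac12$ mod $2$. If $m(\Sigma)=\frac12$, then by~\eqref{glue} and Theorem~\ref{closed} there is a positive definite spin filling with $b_2=2$. By Donaldson's theorem $H_2(P)$ then embeds in $-\Z^9$, and the three $(-3)$--vectors have characteristic sum, hence disjoint supports. The roots orthogonal to them span $3A_2$, which does not contain $A_4$. Therefore $m(\Sigma)<0<\mbar(\Sigma)$. So Theorem~\ref{basic} applies to $\Sigma$, while the criterion of~\cite{BL} does not.
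\end{example}

\section{Some computations for circle bundles}\label{bundles}

Let $\nu$ be the disc bundle of Euler number $-n$ over a surface $F$ of genus $g$, where $n>g$, and let $Y=-\partial\nu$. Choose a metric of constant curvature on $F$ and a connection $i\eta$ of constant curvature, and give $Y$ the metric $\eta^2+g_F$. With our orientation
\[
*d\eta=-\xi\eta,\qquad \xi=2\pi n/\operatorname{area}(F)>0 .
\]
The space $\cH$ of harmonic 1--forms on $Y$ is pulled back from $F$. We identify it with $\C^g$ by $h\mapsto h^{0,1}$. We write $\langle\,,\rangle$ and $\|\cdot\|$ for the real $L^2$ product and norm.

Pull back a spin structure from $F$ to $Y$. Let $D$ be the Dirac operator of the connection pulled back from $F$. It differs from the Riemannian Dirac operator by a real constant $c=O(\xi)$, see~\cite[Section 5]{MOY}. For a real 1--form $a$ put $D_a=D+ia\cdot{}$, and let $\gamma$ be the involution $i\eta\cdot{}$.

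For $h\in\cH$ we have $D_h=V+H_h$, where $V$ is the derivative along the fibres followed by Clifford multiplication by $\eta$. The horizontal part $H_h$ anticommutes with $\gamma$ and with $V$, so
\[
\|D_h\psi\|^2=\|V\psi\|^2+\|H_h\psi\|^2 .
\]
The operator $V$ has integer eigenvalues, and its kernel consists of the \emph{invariant} spinors, those coming from $F$. In particular $\ker D_h$ consists of invariant spinors. On these $D_h$ is $\sqrt2(\bar\partial_h+\bar\partial_h^*)$, where $\bar\partial_h=\bar\partial+ih^{0,1}$ acts on $K_F^{1/2}$, and $\gamma$ is the grading. An invariant spinor $\phi$ is called \emph{pure} if $\gamma\phi=\pm\phi$.

We use the conventions of~\cite{KM}. The Chern--Simons--Dirac functional is
\[
\cL(a,\psi)=\tfrac12\langle *da,a\rangle+\tfrac12\langle D_a\psi,\psi\rangle .
\]
It is gauge invariant, and its gradient is $(*da+\tau(\psi),D_a\psi)$, where $\langle\tau(\psi),a\rangle=\frac12\langle ia\cdot\psi,\psi\rangle$. It is also invariant under $G=\operatorname{Pin}(2)=S^1\cup jS^1$, which acts on spinors through the quaternionic structure and on forms through the sign representation $\Rt$. Note that $j$ anticommutes with $\gamma$.

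By~\cite[Theorems 1 and 5.9.1]{MOY}, the irreducible critical points of $\cL$ correspond to effective divisors on $F$ whose degree is less than $g-1$ and congruent to $g-1$ mod $n$. As $n>g$, \emph{all critical points are reducible}.

Let $L^{-1}$ be the inverse of $*d$ on coexact forms, extended by zero on closed forms, and put
\[
Q(\psi)=-\langle L^{-1}\tau(\psi),\tau(\psi)\rangle .
\]
As $L^{3/2}\subset L^2_{-1/2}$, this is a continuous quartic form on $L^3$. If $a$ is coclosed we write $a=h+b$ with $h\in\cH$ and $b$ coexact, and set $b'=b+L^{-1}\tau(\psi)$. Completing the square gives
\begin{equation}\label{square}
2\cL(a,\psi)=\langle *db',b'\rangle+\langle D_h\psi,\psi\rangle+Q(\psi).
\end{equation}

\begin{lemma}\label{pure}
Let $\phi\neq0$ be an invariant spinor.
\begin{enumerate}
\item If $\phi$ is pure, then $Q(\phi)>0$.
\item If $D_h\phi=0$ for some $h\in\cH$ and $\tau(\phi)\perp\cH$, then $\phi$ is pure.
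\end{enumerate}
\end{lemma}

\begin{proof}
If $\phi$ is pure, then $\tau(\phi)=u\eta$ with $u=\pm\frac12|\phi|^2$, a function on $F$ with mean value $u_0\ne0$. There is a coexact form $\theta$ on $F$ whose pullback satisfies $*d\theta=(u-u_0)\eta$. Thus $L^{-1}\tau(\phi)=\theta-u_0\eta/\xi$. As $\theta$ is pointwise orthogonal to $\eta$, we get $Q(\phi)=u_0^2\operatorname{vol}(Y)/\xi>0$.

In the second case, the first component of $\phi$ and the conjugate of the second are holomorphic sections of the Serre dual line bundles $(K_F^{1/2},\bar\partial_{\pm h})$. Their product $\omega$ is a holomorphic 1--form. Up to a non--zero constant, $\langle\tau(\phi),h'\rangle$ is the real part of $\int_F (h')^{0,1}\wedge\omega$. If this vanishes for all $h'\in\cH$, then $\omega=0$, so one of the two factors is zero.
\end{proof}

\begin{lemma}\label{loj}
There is a constant $C$ such that, with $r=\|\operatorname{grad}\cL(a,\psi)\|$, every smooth configuration satisfies
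\[
\|\psi\|+\|\nabla_a\psi\|\le C(r^{1/3}+r),\qquad\text{and}\qquad |\cL(a,\psi)|\le Cr^{4/3}\ \text{ if } r\le1 .
\]
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula gives $\|da\|^2+\|\nabla_a\psi\|^2+\|\psi\|^4_{L^4}\le C(1+r^2)$. This proves the claim when $r$ is bounded away from zero, and the case $r=0$ is clear. So consider a sequence with $r_i\to0$. We may assume that $a_i=h_i+b_i$ is coclosed and $h_i\to h$. The sequence is bounded in $L^2_1$, and by ellipticity a subsequence converges in $L^2_1$ to a critical point, which is reducible. Hence $s_i=\|\psi_i\|_{L^2_1}\to0$, and the first component of the gradient gives $\|b_i\|_{L^2_1}\le C(r_i+s_i^2)$. Consequently $|\cL|\le C(r_i^2+s_i^4+r_is_i)$, and it is enough to show that $s_i^3=O(r_i)$.

Otherwise $r_i=o(s_i^3)$ along a subsequence. Then $\phi_i=\psi_i/s_i$ and $c_i=b_i/s_i^2$ are bounded in $L^2_1$, and in $L^2$
\begin{equation}\label{scaled}
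*dc_i=-\tau(\phi_i)+o(1),\qquad s_i^{-2}D_{h_i}\phi_i=-ic_i\cdot\phi_i+o(1).
\end{equation}
A subsequence converges in $L^2_1$ to a pair $(c_\infty,\phi)$ with $\phi\ne0$, $D_h\phi=0$ and $*dc_\infty=-\tau(\phi)$. By Lemma~\ref{pure}, $\phi$ is pure and $Q(\phi)>0$.

Since $\gamma H_{h_i}$ is skew--adjoint and $V$ has integer eigenvalues,
\[
|\langle D_{h_i}\phi_i,\gamma\phi_i\rangle|=|\langle V\phi_i,\gamma\phi_i\rangle|\le\|V\phi_i\|^2\le\|D_{h_i}\phi_i\|^2=O(s_i^4).
\]
Pairing the second equation of~\eqref{scaled} with $\gamma\phi_i$, we obtain in the limit $\langle c_\infty,\tau(\phi)\rangle=0$. But $c_\infty=-L^{-1}\tau(\phi)$, so this says that $Q(\phi)=0$, a contradiction.
\end{proof}

We now reduce $D_h$ to finite dimensions. Fix $R>0$, let $B\subset\cH$ be the open ball of radius $R+1$, and choose $\Lambda>2\sup_{h\in B}\|h\|_{L^\infty}$. Decompose the spinors as $P^-\oplus E\oplus P^+$ according to the eigenvalues of $D$ in $(-\infty,-\Lambda)$, $[-\Lambda,\Lambda]$ and $(\Lambda,\infty)$. For $h\in B$ the compression of $D_h$ to $E^\perp$ is invertible. Hence for every $e\in E$ there is a unique $\iota_he\in e+E^\perp$ such that $S_he:=D_h\iota_he$ lies in $E$. The operator $S_h$ is self--adjoint, and $\ker D_h=\iota_h\ker S_h$.

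Split $E=E_0\oplus E_1$, where $E_0$ consists of the invariant spinors and $E_1$ is its orthogonal complement. Then $S_h$ preserves the splitting and is invertible on $E_1$. The eigenspaces $E_0^\pm$ of $\gamma$ in $E_0$ are interchanged by $j$; let $N$ be their complex dimension. The map $\iota_h$ preserves the grading of $E_0$, and $S_h\colon E_0^+\to E_0^-$ is a Schur complement of $\sqrt2\,\bar\partial_h$, hence holomorphic in $h$. For $e_0=\alpha+\beta\in E_0^+\oplus E_0^-$ let $f(h,e_0)$ be the Hermitian product of $S_h\alpha$ with $\beta$. This function is $G$--invariant, and it is holomorphic in $(h,\alpha,\bar\beta)$.

Every spinor can be written uniquely as $\psi=\iota_h(e_0+e_1)+v$ with $e_0\in E_0$, $e_1\in E_1$ and $v\in E^\perp$, and then
\begin{equation}\label{schur}
\langle D_h\psi,\psi\rangle=2\re f(h,e_0)+\langle S_he_1,e_1\rangle+\langle D_hv,v\rangle .
\end{equation}
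The next lemma is the source of the factor two gained in this paper.

\begin{lemma}\label{stein}
Let $W$ be a real representation of $G$ with $\dim W\ge 2N+g-1$. There is a continuous $G$--map $\Phi\colon B\times E_0\to W$, positively homogeneous of degree two in $e_0$, such that $\Phi(h,e_0)=0$ only if $e_0$ is pure or $\re f(h,e_0)>0$.
\end{lemma}

\begin{proof}
The group $G$ acts freely on ${\mathcal S}=B\times S(E_0^+)\times S(E_0^-)$, where $S(\cdot)$ denotes the unit sphere. We claim that zero is a regular value of $\re f$ on $\mathcal S$. At a critical point with $\re f=0$, homogeneity gives $S_h\alpha=S_h\beta=0$. So $\phi=\iota_h(\alpha+\beta)$ lies in $\ker D_h$ and is not pure. The derivative of $\re f$ in a direction $h'\in\cH$ is $\langle\tau(\phi),h'\rangle$, and by Lemma~\ref{pure} it is non--zero for some $h'$. This proves the claim.

Let ${\mathcal N}=\{\re f\le0\}\subset{\mathcal S}$. Then ${\mathcal N}/G$ is a manifold with boundary and is homotopy equivalent to its interior. Consider
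\[
{\mathcal M}=\{(h,\alpha\otimes\bar\beta)\mid f(h,\alpha+\beta)=-1\}\subset B\times\bigl(E_0^+\otimes\overline{E_0^-}\bigr).
\]
The tensors of rank one form a complex manifold of dimension $2N-1$, closed in the complement of the origin, and $f$ is linear in the tensor. Therefore $\mathcal M$ is a closed complex submanifold of dimension $2N+g-2$, and so it is Stein. The map
\[
(h,\alpha,\beta)\mapsto\bigl((h,-f^{-1}\alpha\otimes\bar\beta),\arg f\bigr)
\]
identifies $(\operatorname{int}{\mathcal N})/S^1$ with ${\mathcal M}\times(\frac\pi2,\frac{3\pi}2)$. The element $j$ acts trivially on the interval, hence freely on $\mathcal M$, and this action is holomorphic. Thus ${\mathcal M}/j$ is Stein. By the theorem of Andreotti and Frankel~\cite{AF}, a Stein manifold of complex dimension $d$ has the homotopy type of a CW complex of dimension at most $d$.

It follows that the vector bundle ${\mathcal N}\times_GW$ over ${\mathcal N}/G$, whose rank exceeds $2N+g-2$, has a nowhere vanishing section. Extend the corresponding $G$--map ${\mathcal N}\to W\setminus0$ to a $G$--map $\Phi_1\colon{\mathcal S}\to W$. Put $\Phi(h,\alpha+\beta)=|\alpha||\beta|\,\Phi_1(h,\alpha/|\alpha|,\beta/|\beta|)$, and $\Phi=0$ on pure spinors.
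\end{proof}

The negative spectral subspaces of $S_h$ on $E_1$ form a $G$--vector bundle over $B$. As $B$ is equivariantly contractible, this bundle is isomorphic to $B\times E_1^{<0}$, where $E_1^{<0}$ is the negative spectral subspace of $D$ in $E_1$. Let $\kappa_h\colon E_1\to E_1^{<0}$ be the spectral projection followed by this isomorphism. Denote by $\Pi^-$ the negative spectral projection of $*d$. For $a=h+b$ coclosed with $h\in B$, our boundary condition will be the vanishing of the $G$--map
\[
\Theta(a,\psi)=\bigl(\Pi^-b',\ \operatorname{pr}_{P^-}v,\ \kappa_he_1,\ \Phi(h,e_0)\bigr).
\]

\begin{lemma}\label{positive}
For sufficiently small $\rho>0$, the set $\Omega$ of zeros of $\Theta$ in $L^2_{1/2}$ with $|h|\le R$ and $\|\psi\|_{L^3}\le\rho$ has the following properties.
\begin{enumerate}
\item $\cL\ge0$ on $\Omega$.
\item If $y_i\in\Omega$ converge weakly in $L^2_{1/2}$ to $y$, then $\cL(y)\le\liminf\cL(y_i)$.
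\end{enumerate}
\end{lemma}

\begin{proof}
At a zero of $\Theta$ the term $\langle*db',b'\rangle$ in~\eqref{square} and the three terms on the right of~\eqref{schur} are non--negative. Moreover there is a $\delta>0$ such that, for $|h|\le R$,
\[
\langle S_he_1,e_1\rangle\ge\delta|e_1|^2\ \text{ on }\ker\kappa_h,\qquad
\langle D_hv,v\rangle\ge\delta\|v\|^2_{L^3}\ \text{ on }P^+ .
\]
Suppose that there are zeros with $|h_i|\le R$, $\cL<0$ and $s_i=\|\psi_i\|_{L^3}\to0$. The spinors $\phi_i=\psi_i/s_i$ satisfy the same spinorial boundary conditions, and
\[
0\le\langle D_{h_i}\phi_i,\phi_i\rangle<-s_i^2Q(\phi_i)\to0 .
\]
Hence their components $v$ and $e_1$ tend to zero. A subsequence converges in $L^3$ to a spinor $\iota_he_0\ne0$ with $\Phi(h,e_0)=0$ and $\re f(h,e_0)=0$. This spinor is pure, so $Q(\phi_i)>0$ for large $i$ by Lemma~\ref{pure}. This contradiction proves the first claim.

For the second, note that the finite dimensional components $h_i,e_{0,i},e_{1,i}$ converge, while $v_i$ and $b_i'$ converge weakly in $L^2_{1/2}$ within the positive spectral subspaces. The term $\langle*db',b'\rangle$ is weakly lower semicontinuous there. Furthermore
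\begin{align*}
\langle D_{h_i}v_i,v_i\rangle&\ge\langle D_hv,v\rangle+\delta\|v_i-v\|^2_{L^3}+o(1),\\
Q(\psi_i)&\ge Q(\psi)-C\rho^2\|v_i-v\|^2_{L^3}+o(1),
\end{align*}
by Taylor expansion at the weak limit. It suffices to take $C\rho^2\le\delta$.
\end{proof}

\section{A genus bound}\label{bound}

For $k,q\ge1$, a \emph{Furuta--Mahowald class} of level $(k,q)$ is a stable $G$--map $S^{k\HH}\to S^{q\Rt}$ which restricts to the standard inclusion on $S^0$. Such a class exists only if $q\ge2k+1$~\cite{Fu}. If $k\ge2$ it exists only if $q\ge2k+2$, and if $k=3$ only if $q\ge9$~\cite[Theorem 1.21]{HLSX}. We shall produce these classes from a characteristic surface $F\subset Z$. Put
\[
g=g(F),\qquad p=\tfrac18\bigl(F\cdot F-\sigma(Z)\bigr),\qquad \Delta=2p-g,\qquad b^+=b^+(Z).
\]

Adding copies of $\cpq$ and joining $F$ to the exceptional spheres, we arrange that $F\cdot F=-n$ with $n>g$. The complement of $F$ has a spin structure which does not extend across $F$. By spin surgery on loops in this complement we also arrange that $b_1(Z)=0$. Neither step changes $g$, $p$ or $b^+$.

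Let $X$ be the complement of an open tubular neighborhood of $F$. Then $b_1(X)=0$, $b^+(X)=b^+$, and $\partial X$ is the manifold $Y$ of Section~\ref{bundles}. The spin structure on $Y$ does not extend over a normal disc, so it is pulled back from $F$. Give $X$ a metric with a product collar, and put $X_T=X\cup([0,T]\times Y)$.

\begin{lemma}\label{index}
Let $2d=\dim_\C\ker D$. If the area of $F$ is large, then the Dirac operator on $X_T$, together with the negative spectral projection of $D$ on the boundary, has complex index $p+d$.
\end{lemma}

\begin{proof}
We have $(D+s\gamma)^2=(V+s\gamma)^2+H_0^2$. So $D+s\gamma$ is invertible for $0<|s|<1$, and for $s=\pm\frac12$ it has no spectrum in $(-\frac12,\frac12)$. On $\ker D$ the eigenvalues $\pm1$ of $\gamma$ both have multiplicity $d$. Replacing $D$ by $D\pm\frac12\gamma$ in the boundary condition therefore lowers the index by $d$. For large area $|c|<\frac12$, and we may then replace $D$ by the Riemannian Dirac operator $D'$ without a further change.

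Give $\nu$ the product of the spin structure of $F$ and the canonical spin$^c$ structure of the normal line bundle, with the connection on the determinant line pulled back from $F$. Over $Y$ the tautological section trivializes the determinant line, and the connection form is $\pm i\eta$. Hence the boundary operator is $D'\pm\frac12\gamma$. We obtain a spin$^c$ structure on $Z$ with $c_1$ dual to $\pm[F]$, whose Dirac operator has index $p$. By additivity of the Atiyah--Patodi--Singer index, it remains to show that the index on $\nu$ is zero.

This index is unchanged by deformations of the metric which fix the boundary metric. Use the submersion metric whose fibres are unit hemispheres, for which the boundary is totally geodesic. As the area of $F$ grows, the scalar curvature tends to $2$ and the curvature of the determinant line tends to zero. The boundary term of the Lichnerowicz formula is non--negative under the spectral boundary condition, so kernel and cokernel vanish.
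\end{proof}

\begin{prop}\label{fm}
Let $k,q\ge1$ satisfy $q\ge b^+$ and $4k\le\Delta+1+q-b^+$. Then there is a Furuta--Mahowald class of level $(k,q)$.
\end{prop}

\begin{proof}
\emph{Step 1: the equations.} Fix the area of $F$ as in Lemma~\ref{index}. Consider the Seiberg--Witten equations for $x=(a,\phi)$ on $X_T$. We add to the Dirac operator a $G$--equivariant term of order zero, cut off in the collar of $X$, so that on $[0,T]\times Y$ the equations are the downward gradient flow of $\cL$. Write $x(t)$ for the restriction to $\{t\}\times Y$ and $h(t)$ for the harmonic part of its 1--form. For $t\in\{0,T\}$, the energy identity~\cite[Section 4.5]{KM} reads
\begin{equation}\label{energy}
\int_{X_t}\bigl(|da|^2+|\nabla_a\phi|^2+\tfrac14|\phi|^4\bigr)=-2\cL(x(t))+\int_{X_t}\chi|\phi|^2+c'\!\int_{\{t\}\times Y}|\phi|^2
\end{equation}
for solutions, with a fixed bounded function $\chi$ and a constant $c'$. By continuity of the underlying Weitzenb\"ock identity it holds for solutions of class $L^2_1$. By the Kato and trace inequalities the last two terms can be absorbed, and the left hand side is at most $C_t-4\cL(x(t))$.

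\emph{Step 2: solutions with $\cL(x(T))\ge0$.} In this step the constants do not depend on $T$. As $\cL$ decreases along the cylinder, \eqref{energy} for $t=0$ shows that $0\le\cL(x(t))\le C$ for all $t$, and that $\|da\|_{L^2(X)}\le C$. Since $b_1(X)=0$, the latter bounds $h(0)$.

Let $r(t)=\|\operatorname{grad}\cL(x(t))\|$, so that $\dot\cL=-r^2$ and $|\dot h|\le r$. Where $r\ge1$ we have $r\le-\dot\cL$. Where $r\le1$ and $\cL>0$, Lemma~\ref{loj} gives $r\le-C\cL^{-3/4}\dot\cL$. Once $\cL$ vanishes, so does $r$. Thus $\int_0^Tr\,dt\le C$, and there is a constant $R$ such that
\begin{equation}\label{drift}
|h(T)|<R .
\end{equation}
At some time in $[0,T-1]$ we have $r^2\le C/(T-1)$. For large $T$, Lemma~\ref{loj} now gives
\[
\int_{T-1}^Tr^2dt\le\cL(x(T-1))\le C(T-1)^{-2/3}.
\]
By the first estimate of the same lemma and the flow equation, the integral of $|\phi|^2+|\nabla_a\phi|^2$ over $[T-1,T]\times Y$ tends to zero. The Kato and trace inequalities imply that, uniformly in the solution,
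\begin{equation}\label{small}
\|\phi(T)\|_{L^3(Y)}\to0\qquad\text{as }T\to\infty .
\end{equation}

\emph{Step 3: the map.} Use the constant $R$ of~\eqref{drift} in Section~\ref{bundles}, and take $\Lambda$ so large that $N+p\ge2k$. Let $A^-$ be the image of $\Pi^-$. Let $\mathcal U$ be the space of $L^2_2$ configurations on $X_T$ in the double Coulomb gauge of Khandhawit, which means that $a$ and its restriction to the boundary are both coclosed. Consider
\begin{gather*}
\ell\colon{\mathcal U}\to L^2_1(\Lambda^+\oplus{\mathbb S}^-)\oplus L^2_{3/2}(A^-\oplus P^-)\oplus E_1^{<0},\\
\ell(a,\phi)=\bigl(d^+a,\ {\mathcal D}\phi,\ \Pi^-a(T),\ \operatorname{pr}_{P^-}\phi(T),\ 0\bigr),
\end{gather*}
where $\mathcal D$ is the modified Dirac operator and ${\mathbb S}^-$ the negative spinor bundle. By~\cite[Proposition 2]{Kh}, $\ell$ is Fredholm and satisfies an elliptic estimate. (That result is stated for higher Sobolev exponents, but its proof uses only the Atiyah--Patodi--Singer theory of~\cite[Chapter 17]{KM}, which applies to $L^2_2$.)

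With the non--positive spectral projection, the index on forms would be $b_1(X)-b^+-b_1(Y)$ by the same proposition. We leave the harmonic part free, so it is $-b^+$. The negative spectral subspace of $D$ in $E_0$ has dimension $N-d$, and it is omitted from the target. So by Lemma~\ref{index} the complex index on spinors is $p+N$. This number is even because $\ell$ is quaternionic on spinors. Put
\[
W=\HH^{(p+N)/2-k}\oplus\Rt^{\,q-b^+}.
\]
Our hypothesis says precisely that $\dim W\ge2N+g-1$. Choose $\Phi$ by Lemma~\ref{stein} and then $\rho$ by Lemma~\ref{positive}. Finally fix $T$ so that the norm in~\eqref{small} is less than $\rho$.

Add $W$ to the target of $\ell$, and call the resulting space $\mathcal V$. The equivariant index of $\ell$ is now $k\HH-q\Rt$. Let $\cF(x)\in\mathcal V$ consist of the Seiberg--Witten map and $\Theta(x(T))$. It is defined on the set
\[
{\mathcal U}'=\{x\in{\mathcal U}\mid |h(T)|\le R,\ \|\phi(T)\|_{L^3}\le\rho\}.
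\]
The difference $\cF-\ell$ is continuous and takes bounded sets to precompact sets. Indeed it consists of pointwise quadratic terms on $X_T$, the term $\Pi^-L^{-1}\tau(\phi(T))$, and continuous functions of the finite dimensional variables $(h,e_0,e_1)$. By Lemma~\ref{positive} and Step~2, every zero of $\cF$ satisfies both inequalities defining ${\mathcal U}'$ strictly.

\emph{Step 4: the zeros are bounded.} Let $x_i$ be a sequence of zeros. As $b_1(X)=0$, Hodge theory gives $\|a\|_{L^2_1}\le C\|da\|$ in our gauge. So~\eqref{energy} for $t=T$ bounds $x_i$ in $L^2_1$. Pass to a subsequence which converges weakly to a solution $x$ of the equations on $X_T$.

The last two terms of~\eqref{energy} converge, and $\cL(x(T))\le\liminf\cL(x_i(T))$ by Lemma~\ref{positive}. Hence the upper limit of the left hand side is at most its value at $x$. Each of its three terms is weakly lower semicontinuous, so each converges. It follows that $da_i\to da$ in $L^2$ and $\phi_i\to\phi$ in $L^4$. Thus $x_i\to x$ in $L^4$.

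Given $\varepsilon>0$, choose a smooth $x'$ with $\|x_i-x'\|_{L^4}<\varepsilon$ for large $i$. The $L^2_{3/2}$ norm of $L^{-1}\tau(\phi_i(T))$ is controlled by the $L^2_1$ norm of $\tau(\phi_i)$ on a collar. The elliptic estimate and the equation $\cF(x_i)=0$ therefore give
\[
\|x_i\|_{L^2_2}\le C+C\bigl\||x_i|\,|\nabla x_i|\bigr\|_{L^2}\le C+C\varepsilon\|x_i\|_{L^2_2}+C\|x'\|_{L^\infty}\|x_i\|_{L^2_1},
\]
with $C$ independent of $\varepsilon$. For small $\varepsilon$ this bounds the subsequence in $L^2_2$. Hence all zeros lie in some open ball of $\mathcal U$.

\emph{Step 5: finite dimensional approximation.} Let $U$ be the intersection of this ball with the interior of ${\mathcal U}'$. It is a bounded, convex, invariant neighborhood of the origin, and $\cF$ has no zeros on $\partial U$. A compact perturbation of a Fredholm operator is proper on closed bounded sets, so $\|\cF\|\ge2\delta'$ on $\partial U$ for some $\delta'>0$. Choose a finite dimensional invariant subspace ${\mathcal V}_0\subset\mathcal V$, transverse to $\ell$, such that $(\cF-\ell)(\overline U)$ lies within $\delta'$ of ${\mathcal V}_0$. Put ${\mathcal U}_0=\ell^{-1}({\mathcal V}_0)$.

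The map $\ell+\operatorname{pr}_{{\mathcal V}_0}(\cF-\ell)$ from $\overline U\cap{\mathcal U}_0$ to ${\mathcal V}_0$ has no zeros on the boundary. It thus defines a $G$--map $S^{{\mathcal U}_0}\to S^{{\mathcal V}_0}$. Both representations are sums of copies of $\HH$ and $\Rt$, and their difference is $k\HH-q\Rt$. On the $S^1$--fixed subspace the map equals $\ell$, which is injective there because it has no zeros on $\partial U$. Just as for the monopole map of a closed spin manifold~\cite[Theorem 1.14]{HLSX}, its stable class is a Furuta--Mahowald class of level $(k,q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
If $q\ge b^+$ and there is no class of level $(k,q)$, then Proposition~\ref{fm} gives
\[
\Delta\le b^++4k-q-2 .
\]
The levels $(1,2)$, $(2,5)$ and $(3,8)$ yield $\Delta\le b^+$ for $b^+\le2$, $\Delta\le b^++1$ for $b^+\le5$, and $\Delta\le b^++2$ for $b^+\le8$. This is the first statement. For the second take $k=\lfloor b^+/2\rfloor\ge2$ and $q=2k+1$.
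\end{proof}

\begin{remark}
Example~\ref{hyper} suggests that $\Delta\le\frac43b^+$ holds without restriction on $b^+$. For a small sphere in a spin manifold this is the $11/8$ conjecture. Our argument does not reach it for $b^+\ge9$, since a class of level $(4,11)$ exists~\cite{HLSX}. For the same spheres, the second statement of Theorem~\ref{closed} is the $10/8+4$ theorem. We do not recover the refinement in~\cite{LQ}.
\end{remark}

\section{A sharp surgery estimate}

Let $\Sigma$ be the result of surgery with odd framing $n$ on a knot $K$. Under a congruence condition on $R(\Sigma)$ whose role is to force $n>0$, Theorem~2 of~\cite{BL} states that
\[
g^*(K)\ge\tfrac18\bigl(\#H_1(\Sigma;\Z)-1+4m(\Sigma)\bigr)-\mu,
\]
where $\mu\in\{0,1\}$ is the Arf invariant of $K$. We can now double the main term and treat framings of both signs.

\begin{thm}\label{surgery}
Let $\epsilon$ be the sign of $n$ and $t=M(\Sigma)+\frac14(n-\epsilon)$. If $t>0$, then $g^*(K)\ge t-\epsilon$. In particular, for every odd $n>0$,
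\[
g^*(K)\ge\tfrac14\bigl(\#H_1(\Sigma;\Z)-1+4m(\Sigma)\bigr)-1 .
\]
\end{thm}

\begin{proof}
The trace $X_2$ of the surgery contains a characteristic surface $F_2$ of genus $g^*(K)$ and square $n$. Thus
\[
\wbar(X_2,F_2)=\tfrac14(\epsilon-n)+1+\epsilon+g^*(K).
\]
Choose $(X_1,F_1)$ with $w(X_1,F_1)=M(\Sigma)$. Equation~\eqref{glue} becomes
\[
t-g^*(K)-1-\epsilon=\Delta(Z,F)-2b^+(Z).
\]
If $b^+(Z)>0$, the right hand side is at most $-1$ by Theorem~\ref{closed}, which is the claim. If $b^+(Z)=0$, then $\epsilon=-1$, and~\eqref{don} gives $t\le0$. The last statement follows from $m\le M$, and is trivial when $t\le0$.
\end{proof}

\begin{remark}
For $n>0$, the results of~\cite{Ra,NW} give an inequality of the same form with $-d(\Sigma)$ in place of $M(\Sigma)$, where $d$ is the correction term of the spin structure. The number $M$ is not bounded in terms of $d$. The manifold obtained by $-1$ surgery on the positive torus knot $T_{2,2g+1}$ has $d=0$, whereas $M=g-1$ for odd $g$ by the corollary below.
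\end{remark}

\begin{example}\label{torus}
Let $g$ be odd. The Hirzebruch surface which compactifies the line bundle ${\mathcal O}(g+1)$ over $\C P^1$ is spin. It contains the rational curve $y^2=x^{2g+1}z$, where $[x:z]\in\C P^1$ and $y$ is the fibre coordinate. The class of this curve is even and has square $4g+4$, and its only singularity is the cone on $T_{2,2g+1}$.

For odd $n\le4g+3$, blow up $4g+4-n$ smooth points of the curve. The proper transform is characteristic, and a regular neighborhood of it is the trace of $n$ surgery on $T_{2,2g+1}$. The complement, with its orientation reversed, is a spin filling of the surgered manifold $\Sigma$. It has $\sigma=4g+4-n+\epsilon$ and $2b^-=1-\epsilon$. Hence
\[
m(\Sigma)\ge g+\epsilon-\tfrac14(n-\epsilon).
\]
\end{example}

As $g^*(T_{2,2g+1})\le g$, Theorem~\ref{surgery} gives the opposite inequality for $M(\Sigma)$. This determines both invariants and shows that the theorem cannot be improved for either sign of the framing.

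\begin{cor}
Let $g\ge1$ and $n\le4g+3$ be odd, let $\epsilon$ be the sign of $n$, and let $\Sigma$ be the result of $n$ surgery on $T_{2,2g+1}$. Then
\[
m(\Sigma)=M(\Sigma)=g+\epsilon-\tfrac14(n-\epsilon),
\]
and $g^*(T_{2,2g+1})=t-\epsilon$ in the notation of Theorem~\ref{surgery}.
\end{cor}

\end{document}
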